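\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The Kosterlitz-Thouless transition in the spin-boson model]
{The Kosterlitz-Thouless transition in the Ohmic spin-boson model and the inverse square Ising chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

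\begin{abstract}
We study the spin-boson model with Ohmic coupling at small tunneling amplitude, and the Ising chain with inverse square interaction at large nearest neighbor coupling. The field is integrated out scale by scale, and each scale is dressed with a coherent factor determined by the magnetization found on the preceding ones. This yields the scaling equations of Anderson, Yuval, and Hamann with controlled remainders. We deduce that the magnetization jumps from zero to exactly $\alpha_c^{-1/2}$ at the critical coupling $\alpha_c$ and leaves this value with a square root singularity. Critical correlations approach their limit like $1/\log t$, and the crossover time of the disordered phase has an essential singularity. We also identify the decay exponent in the intermediate phase close to $\alpha_c$, as conjectured by Imbrie and Newman.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
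\tableofcontents

\section{Introduction and main results}

\subsection{The general framework}

A two-level system coupled to a massless Bose field with Ohmic spectral density stops tunneling when the coupling constant $\alpha$ reaches a critical value $\alpha_c$; see \cite{Leggett}. By the Feynman-Kac formula the system is an Ising model on the line whose interaction decays like $t^{-2}$, and $\alpha_c$ marks the onset of long range order. Thouless \cite{Thouless} argued that the magnetization $M$ of such a model is discontinuous. Anderson, Yuval, and Hamann \cite{AYH,AY} proposed scaling equations which, near the transition, read
\begin{equation}\label{KT}
\frac{dx}{dl}=-v\,,\qquad \frac{dv}{dl}=-2xv\,.
\end{equation}
Here $l$ is the logarithm of the time scale, $1+x$ is the effective coupling, and $\sqrt v$ is the effective rate of spin flips. These are also the Kosterlitz-Thouless (KT) equations of vortex unbinding. They lead to four predictions \cite{AY,Kosterlitz,BCRS,BrayMoore,Chakravarty}: a universal jump $\alpha_cM(\alpha_c)^2=1$, a square root singularity of $M$ above $\alpha_c$, logarithmic decay of correlations at $\alpha_c$, and a time scale diverging like $\exp(\mathrm{const}/\sqrt{\alpha_c-\alpha})$ below $\alpha_c$.

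The existence of the transition in the Ising chain is due to Fr\"ohlich and Spencer \cite{FS}. Aizenman, Chayes, Chayes, and Newman \cite{ACCN} proved that $M=0$ or $\alpha M^2\ge1$; shorter proofs of both results are given in \cite{DGT}. Imbrie and Newman \cite{IN} showed that $\alpha_c\to1$ when the nearest neighbor coupling becomes large, and they discovered an intermediate ordered phase with slowly decaying truncated correlations. They bounded the decay exponent from above by $\min\{2(\alpha M^2-1),2\}$ and conjectured equality. The transition and the jump in the spin-boson model were established in \cite{SpohnDuemcke,Spohn}; see \cite{BHKP} for recent work on the consequences for ground states. To our knowledge none of the four predictions has been proved in either model, for any positive tunneling amplitude. The closest result of KT type known to us concerns a different system: Falco \cite{Falco} constructed the critical line of the two-dimensional Coulomb gas at small activity.

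In this article we prove all four predictions, and the conjecture of Imbrie and Newman near $\alpha_c$, when the tunneling amplitude is small.

The main idea is taken from the analysis of the semi-relativistic Pauli-Fierz model by K\"onenberg and Matte \cite{KM}, which is a variant of Pizzo's iterative perturbation theory \cite{Pizzo}. There the photons are added one energy shell at a time. The $j$-th shell is dressed with a coherent factor computed from the \emph{running} velocity $\nabla E_j$, and earlier dressings are never revised. This cancels the marginal part of the interaction exactly and leaves an irrelevant remainder. In our setting a running magnetization $m_j$ plays the role of $\nabla E_j$. The new feature is that two dressings compete, one for each sign of the spin. Their overlap reduces the tunneling amplitude, tunneling in turn reduces $m_j$, and this feedback is \eqref{KT}. As in \cite{KM}, observables are recovered from ground state energies by a Hellmann-Feynman argument.

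Since $\alpha$ is not small, we carry out the iteration on path space. There we borrow finite range covariances, reblocking of polymers, and the extraction of relevant parts from the renormalization group method described in \cite{Brydges}.

\subsection{The models and main results}

The \emph{spin-boson Hamiltonian} acts in the tensor product of $\CC^2$ and the bosonic Fock space over $L^2((0,\infty),d\omega)$. It is given by
\[
H:=-\Delta\,\sigma_1+\sigma_3\,(a^\dagger(g)+a(g))+d\Gamma(\omega)\,,\qquad
|g(\omega)|^2=\tfrac{\alpha}{2}\,\omega\,\chi(\omega)\,.
\]
Here $\sigma_1,\sigma_3$ are Pauli matrices and $\alpha,\Delta>0$. The cutoff function $\chi\ge0$ is fixed. We assume that $\int\omega\chi\,d\omega<\infty$ and that $\chi(\omega)=1+\bigO(\omega^{\vartheta})$, as $\omega\to0$, for some $\vartheta\in(0,1]$. Let $H_\rho$ be the Hamiltonian containing only the modes $\omega\ge\rho$, with normalized ground state $\psi_\rho$ and ground state energy $E_\rho$. We set
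\[
G(t):=\lim_{\rho\downarrow0}\big\langle\sigma_3\psi_\rho\,\big|\,e^{-|t|(H_\rho-E_\rho)}\sigma_3\psi_\rho\big\rangle\,.
\]
The \emph{Ising chain} has spins $S_i=\pm1$, $i\in\ZZ$, and the Boltzmann weight
\[
\exp\Big(\frac\alpha2\sum_{i<j}\frac{S_iS_j}{(j-i)^2}+J\sum_iS_iS_{i+1}\Big)\,.
\]
In this case we put $\Delta:=e^{-2J}$ and $\chi(\omega):=\omega^2/(4\sinh^2(\omega/2))$. We let $G$ be the piecewise linear interpolation of $\langle S_0S_t\rangle$, taken in the infinite volume limit with free boundary conditions.

For both models we define the magnetization $M=M(\alpha)\ge0$ and the crossover time $\xi_\delta=\xi_\delta(\alpha)$ by
\[
M^2:=\lim_{t\to\infty}G(t)\,,\qquad
\xi_\delta:=\inf\{t>0:\ \alpha\,G(t)\le1-\delta\}\,.
\]
We also introduce the function $w$ and the constant $\kappa>0$ by
\begin{align}\nonumber
w(t)&:=\frac12\int_0^\infty\omega\,\chi(\omega)\,e^{-\omega|t|}d\omega\,,
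\\\label{kappa}
4\int_0^\infty\min\{t,r\}\,w(t)\,dt&=2\log(r/\kappa)+\bigO(r^{-\vartheta})\,,\quad r\to\infty\,.
\end{align}
For instance, $\kappa=1$ if $\chi(\omega)=e^{-\omega}$.

\begin{thm}\label{thm1}
For either model there exist $\Delta_0,\delta_0>0$ with the following property. For every $\Delta\in(0,\Delta_0]$, there are $\alpha_c=1+2\kappa\Delta+\bigO(\Delta^2)$ and $\gamma>0$ such that:

\smallskip\noindent(1) $M(\alpha)=0$ for $\alpha<\alpha_c$, and $\alpha_c\,M(\alpha_c)^2=1$.

\smallskip\noindent(2) As $\alpha\downarrow\alpha_c$,
\[
\alpha\,M(\alpha)^2-1=(1+o(1))\sqrt{\gamma\,(\alpha-\alpha_c)}\,.
\]
(3) For every $\delta\in(0,\delta_0]$, as $\alpha\uparrow\alpha_c$,
\[
\log\xi_\delta(\alpha)=\frac{\pi+o(1)}{\sqrt{\gamma\,(\alpha_c-\alpha)}}\,.
\]
\end{thm}

\begin{thm}\label{thm2}
In the situation of Theorem~\ref{thm1} the following holds, as $t\to\infty$:

\smallskip\noindent(1) At $\alpha=\alpha_c$,
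\[
G(t)=\frac1{\alpha_c}\Big(1+\frac1{\log t}+\bigO\Big(\frac{\log\log t}{\log^2t}\Big)\Big)\,.
\]
(2) If $\alpha>\alpha_c$ is sufficiently close to $\alpha_c$, then $G(t)-M^2\asymp t^{-2(\alpha M^2-1)}$.
\end{thm}

Both theorems are proved in Section~\ref{sec-phases}. They follow from the description of the flow in Propositions~\ref{prop-KT} and~\ref{prop-crit} and from the formula for $G$ in Proposition~\ref{prop-HF}.

\begin{rem}
(1) The same constant $\gamma$ occurs on both sides of the transition. Hence $\alpha M^2-1$ at $\alpha_c+\ve$, multiplied by $\log\xi_\delta$ at $\alpha_c-\ve$, converges to $\pi$, as $\ve\downarrow0$, whatever $\chi$ and $\Delta$ are.

\smallskip\noindent(2) For $\alpha$ near $\alpha_c$, the spatial mean of the spin has modulus $M$ almost surely in every stationary Gibbs measure; see Section~\ref{sec-phases}. In particular, $M$ is the spontaneous magnetization.

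\smallskip\noindent(3) We make no claim for large $\Delta$. Moreover, $\xi_\delta$ is the time at which $G$ leaves its plateau. Part~(3) of Theorem~\ref{thm1} therefore bounds the susceptibility $\int G$ from below by an essential singularity, but we do not prove a matching upper bound.
\hfill$\Diamond$
\end{rem}

\noindent{\bf Convention.} The letter $c$ stands for positive constants that may change from line to line. They may depend on $\chi$ and, once these have been fixed, on the parameters $L,A,\ell_0$ introduced below. Unless stated otherwise they do not depend on the scale index, on $\alpha$, or on $\Delta$.

\section{Gibbs measures and an a priori bound on the magnetization}\label{sec-Gibbs}

In this section we put both models in a common form and recall the standard facts used later on. We then prove the inequality of Thouless in the form we need.

Let $\nu$ be Lebesgue measure in the spin-boson model and the counting measure on $\ZZ+\frac12$ in the chain. On piecewise constant paths $S:[0,T]\to\{\pm1\}$ let $\Pi(dS)$ be the measure that sums over $S(0)$ and gives the weight $\Delta^n\nu(dt_1)\cdots\nu(dt_n)$ to jumps at $t_1<\dots<t_n$. For even $W\in L^1(\RR)$, the pressure is
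\[
p(W):=\lim_{T\to\infty}\frac1T\log\int\exp\Big(\frac12\int_0^T\!\!\int_0^TW(t-t')S(t)S(t')\,dt\,dt'\Big)\Pi(dS)\,.
\]
It satisfies $|p(W)-p(W')|\le\frac12\|W-W'\|_1$. Both models correspond to $W=\alpha w$. For the spin-boson model this is the Feynman-Kac formula \cite{SpohnDuemcke}. For the chain, the integral of $w(t-t')$ over two unit cells at distance $n\ge1$ equals $1/(2n^2)$ by our choice of $\chi$. With $\varrho:=w''$ on $(0,\infty)$ we have
\begin{equation}\label{polya}
w(t)=\int_0^\infty(r-|t|)_+\,\varrho(r)\,dr\,,\qquad
0\le\varrho(r)=3r^{-4}\big(1+\bigO(r^{-\vartheta})\big)\,,\quad r\to\infty\,.
\end{equation}

Let $\mu$ be a Gibbs measure for $\alpha w$, in the sense of the DLR equations, which is stationary under the translations preserving $\nu$. Let $\overline S$ denote the spatial mean of the path, which exists almost surely. We set
\[
G_\mu(t):=\int_0^1\mu[S(u)S(u+t)]\,du\,,\qquad
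\overline G_\mu(r):=\frac1{r^2}\int_\RR(r-|t|)_+G_\mu(t)\,dt\,.
\]
By the ergodic theorem and Jensen's inequality,
\begin{equation}\label{ergodic}
\overline G_\mu(r)\ge\mu[\overline S^{\,2}]=\lim_{r'\to\infty}\overline G_\mu(r')\,.
\end{equation}
We use three standard facts; see \cite{Georgii,SpohnDuemcke,Spohn}.

\smallskip\noindent(F1) $G=G_\mu$, where $\mu$ is the limit of the measures with free boundary conditions. This is a stationary Gibbs measure. By Griffiths' inequalities, which also allow the limits $T\to\infty$ and $\rho\to0$ to be interchanged, $G$ is non-decreasing in $\alpha$. It is non-increasing in $|t|$, by the spectral theorem or by \cite{MMS}.

\smallskip\noindent(F2) A stationary Gibbs measure, conditioned on an event of positive probability defined by $\overline S$, is again a stationary Gibbs measure.

\smallskip\noindent(F3) Stationary Gibbs measures are tangent to the pressure: for bounded, even $V$ of compact support,
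\[
p(\alpha w+V)-p(\alpha w)\ge\frac12\int V(t)\,G_\mu(t)\,dt\,.
\]

\smallskip
For the chain the next lemma follows from \cite{ACCN}, and the jump in the spin-boson model is treated in \cite{Spohn}. Since we need the sharp constant, we include a proof in the continuum. It is a version of the energy-entropy argument of \cite{Thouless,SimonSokal}.

\begin{lem}\label{le-Thouless}
Suppose there is $r>0$ such that $\alpha\overline G_\mu(r)<1$ for every stationary Gibbs measure $\mu$. Then $\overline S=0$ almost surely in every such measure, and $M=0$.
\end{lem}

\begin{proof}
In the chain, \eqref{ergodic} shows that the magnetization $M_+$ of the plus state satisfies $\alpha M_+^2<1$. Hence $M_+=0$ by \cite{ACCN}, and the plus and minus states coincide. This proves the assertion for the chain.

Let $\nu$ be Lebesgue measure and suppose that $\mu(\overline S\ne0)>0$. By (F2), \eqref{ergodic}, and spin flip symmetry we may assume that $\mu(0<\overline S<m)>0$ for some $m$ with $\alpha m^2<1$. Call a path \emph{good} at $a$ if it does not jump at $a$, has at most $N$ jumps in $[a-r_0,a+r_0]$, and its averages over $[a-s,a]$ and $[a,a+s]$ lie in $(0,m]$ for all $s\ge r_0$. By the ergodic theorem we can fix $r_0$ and $N$ such that the probability of being good at both $a$ and $b$ is bounded below uniformly in $a,b$.

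Let $S^{ab}$ be the path $S$ with its sign reversed on $[a,b]$. For $T>r_0$, let $\mathfrak n(S)$ be the number of pairs of jumps $(a,b)\in[0,T]\times[2T,3T]$ of $S$ such that $S^{ab}$ is good at $a$ and $b$. If $(a,b)$ and $(a',b')$ are two such pairs and $a'-a\ge r_0$, then the first pair forces $\int_a^{a'}S<0$ and the second one forces $\int_a^{a'}S>0$. Thus $|a-a'|<r_0$, and likewise $|b-b'|<r_0$. Consequently, $\mathfrak n\le(N+1)^2$.

On the other hand, the DLR equations give
\begin{align*}
\mu[\mathfrak n]&=\Delta^2\int_0^T\!da\int_{2T}^{3T}\!db\;\mu\big[\one(S\text{ good at }a,b)\,e^{-H_{ab}(S)}\big]\,,
\\
H_{ab}(S)&:=2\alpha\int_{[a,b]}\int_{[a,b]^c}w(t-t')S(t)S(t')\,dt'dt\,.
\end{align*}
After two integrations by parts, the portion of the double integral with $t'<a$ equals
\[
\int_0^\infty\!\!\int_0^\infty\varrho(s+s')\Big(\int_a^{\min\{a+s,b\}}S\Big)\Big(\int_{a-s'}^aS\Big)\,ds\,ds'\,.
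\]
For a path that is good at $a$, each inner integral is bounded in modulus by $m$ times the length of its interval plus $r_0$. By \eqref{polya} the expression is at most $\frac12m^2\log T+\bigO(1)$. The portion with $t'>b$ is estimated in the same way. Hence $\mu[\mathfrak n]$ is at least a positive multiple of $T^{2-2\alpha m^2}$, a contradiction for large $T$. Finally, $M=0$ by (F1) and \eqref{ergodic}.
\end{proof}

\section{The dressing transformation}\label{sec-dress}

This section describes a single step of the iteration. The unit of length is the current scale, and the next scale is $L$ times larger. The integer $L\ge32$ and the number $A\ge4$ are fixed in the proof of Proposition~\ref{prop-step}.

\subsection{Renewal representation}

A \emph{block} is an interval $[i-1,i]$, $i\in\ZZ$. For a complex function $\phi$ on a union $X$ of blocks, let $|\phi|_X$ be the sum over these blocks of the $C^{1/3}$-norms of $\phi$ (supremum plus H\"older seminorm). We write $|\phi|_n$ if $X=[0,n]$.

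Let $\fB_A$ be the Banach space of sequences $K=(K_n)_{n\ge1}$ of entire functions $K_n:C^{1/3}([0,n])\to\CC^{2\times2}$ such that $\sigma_1K_n(-\phi)\sigma_1=K_n(\phi)$ and
\[
\|K\|_A:=\sum_{n\ge1}A^n|K_n|<\infty\,,\qquad
|K_n|:=\sup_\phi\|K_n(\phi)\|\,e^{-2|\phi|_n}\,.
\]
Matrix indices are signs $\tau,\tau'=\pm$. We drop the subscript $A$ of the norm when possible. With the concatenation product
\[
(K\tilde K)_n(\phi):=\sum_{0<q<n}K_q(\phi|_{[0,q]})\,\tilde K_{n-q}(\phi(q+\cdot))
\]
the space $\fB_A$ is a Banach algebra. We adjoin a unit $1$ in degree $n=0$.

Two elements concentrated in degree one are distinguished. For $|m|<3/2$, they are
\begin{align*}
I_m(\phi)&:=\exp\Big(m\sigma_3\int_0^1\phi\Big)\,,
\\
P_m(\phi)_{\tau\tau'}&:=\one(\tau\ne\tau')\int_0^1\exp\Big(m\tau\int_0^t\phi+m\tau'\int_t^1\phi\Big)\,\hat\nu(dt)\,.
\end{align*}
They describe a block without and with a single flip. Here $\hat\nu$ is a probability measure on $[0,1]$. We write $P_m'$ for the same expression with $\hat\nu$ replaced by the law of $(i+t)/L$, where $i$ is uniform on $\{0,\dots,L-1\}$ and $t$ has law $\hat\nu$.

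Partition functions will be represented by the formal series
\[
Z[m,K]:=(1-I_m-K)^{-1}\,.
\]
Its $n$-th term is a finite sum over families of intervals $X_1,\dots,X_k\subset[0,n]$ with integer endpoints and disjoint interiors. These intervals, called \emph{polymers}, carry factors $K$, and the remaining blocks carry factors $I_m$.

Conjugation with $\sigma_3$ splits every $K$ into a diagonal part $K^\ev$ and an off-diagonal part $K^\od$. We refer to this symmetry as \emph{parity}.

\subsection{The dressed average over one scale}

Put $\eta_*(dr):=3r^{-4}dr$ on $[1,L]$. Let $\cN$ be the set of complex measures $\eta$ on $[1,L]$ at distance less than $L^{-3}/100$ from $\eta_*$ in total variation. For $\eta\in\cN$, set
\[
C(t):=\int(r-|t|)_+\,\eta(dr)\,,\qquad u(\eta):=\frac13\int r^3\eta(dr)=\log L+\bigO(1)\,.
\]
If $\eta\ge0$, then $C$ is the covariance of a centered stationary Gaussian process $\zeta$. In general we write $\eta=\eta_*+\sum_{k=1}^4i^k\eta_k$ with the Jordan components $\eta_k\ge0$ of $\eta-\eta_*$. We then put $\zeta:=\zeta_*+\sum_ki^{k/2}\zeta_k$, with independent real processes $\zeta_*,\zeta_k$.

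Let $F$ be entire of exponential type. Then $\EE F(\sum_k\sqrt{z_k}\,\zeta_k)$ is entire in the $z_k$, and for positive $z_k$ it depends only on $\sum_kz_k\eta_k$. Therefore $\EE F(\zeta)$ depends only on $\eta$, it does so holomorphically, and the usual Gaussian identities remain valid.

Restrictions of $\zeta$ to sets at distance at least $L$ are independent. Variances and increments of the components of $\zeta$ are controlled by $\int r\,|\eta|(dr)$. Fernique's theorem and H\"older's inequality thus give, for every union $X$ of $n$ blocks,
\begin{equation}\label{fernique}
\EE\,e^{4|\zeta|_X}\le c_L^n\,,\qquad\text{and}\qquad\EE\,e^{4|\zeta|_X}\le c\quad\text{if }n\le2\,.
\end{equation}
In this section $c$ is independent of $L$ and $A$, while $c_L$ may depend on $L$. Moreover, $C*\bar\tau$ and its derivative are bounded by $c$ whenever $|\bar\tau|\le1$.

Given $\psi$ on $[0,n]$, put $\phi(t):=L^{-1}\psi(t/L)$. The norm of $\phi$ on a block is at most $L^{-1}$ times the norm of $\psi$ on the corresponding coarse block. Hence $|\phi|_{nL}\le|\psi|_n$. For $|m-1|<1/20$, we define the \emph{dressed average} of $Z=Z[m,K]$ by $(\cE Z)_0:=1$ and
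\begin{equation}\label{dressed}
(\cE Z)_n(\psi)_{\tau\tau'}:=\lim_{T\to\infty}
\frac{\EE\big[e^{\tau m\int_{-T}^0\zeta}\;Z_{nL}(\phi+\zeta)_{\tau\tau'}\;e^{\tau'm\int_{nL}^T\zeta}\big]}{\EE\,e^{m\int_{-T}^T\zeta}}\,.
\end{equation}
The two exponentials in the numerator are the path space form of a dressing transformation. They put the new modes in the coherent state generated by a static source of strength $\tau m$ or $\tau'm$, instead of the vacuum.

\begin{lem}\label{le-cluster}
If $A$ is large, depending on $L$, and $\|K\|$ is small, depending on $L$ and $A$, then $\cE Z[m,K]=Z[m,K^\sharp]$. Here $K^\sharp\in\fB_{2A}$ is a bounded holomorphic function of $(m,\eta,K)$ which vanishes at $K=0$.
\end{lem}

\begin{proof}
Fix polymers $X_1,\dots,X_k$ and all matrix indices in the expansion of $Z_{nL}$. Define a step function $\bar\tau:\RR\to\{\pm1\}$ as follows. On a block carrying $I_m$ it equals the index of that block, on a polymer it equals the right index, and outside $[0,nL]$ it equals $\tau$ or $\tau'$. For $X=[q,q+n']$ put
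\[
\check K_X(\phi)_{\tau\tau'}:=e^{-m\tau'\int_X\phi}K_{n'}(\phi(q+\cdot))_{\tau\tau'}\,.
\]
By the Gaussian shift formula, the contribution of this term to \eqref{dressed} is
\begin{equation}\label{girsanov}
\exp\Big(m\int_0^{nL}\bar\tau\phi-m^2U(\bar\tau)\Big)\;
\EE\prod_{i=1}^k\check K_{X_i}(\phi+\zeta+m\,C*\bar\tau)\,,
\end{equation}
where
\[
U(\bar\tau):=\iint C(t-t')\,\one(\bar\tau(t)\ne\bar\tau(t'))\,dt\,dt'\,.
\]
We have $|U(\bar\tau)|\le c_Lk$, and $U(\bar\tau)=u(\eta)$ if $\bar\tau$ has exactly one jump.

The \emph{closure} of a polymer is the smallest union of coarse blocks $[(i-1)L,iL]$ containing it. Group the polymers according to the connected components of the union of their closures. Different components are at distance at least $L$. Since $C$ has range $L$, the function $U$ is additive over the components and the expectation factorizes. Furthermore, the shift $C*\bar\tau$ on one component does not depend on the jumps in the others.

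Let $K^\flat_n(\psi)$ be the sum of \eqref{girsanov} over the terms having $[0,nL]$ as their only component. Then $\cE Z$ is the sum of all words in $I_m$ and $K^\flat$ in which no two letters $K^\flat$ are adjacent. That is,
\begin{equation}\label{words}
\cE Z=(1+K^\flat)\big(1-I_m(1+K^\flat)\big)^{-1}=Z[m,K^\sharp]\,,\qquad
K^\sharp:=K^\flat(1+K^\flat)^{-1}\,.
\end{equation}

It remains to bound $K^\flat$. The factors $e^{\pm m\tau'\int_{X_i}\phi}$ in \eqref{girsanov} cancel. By \eqref{fernique}, the term is therefore bounded by $e^{2|\psi|_n}\prod_ic_L^{n_i}|K_{n_i}|$, where $n_i$ is the length of $X_i$. The closure of $X_i$ has at most $n_i/L+2$ coarse blocks. Within a component, each polymer has at most $2L$ possible positions once its predecessor is given. Hence
\[
\|K^\flat\|_{2A}\le\sum_{k\ge1}\Big(2L\sum_{n\ge1}(2A)^{n/L+2}c_L^n|K_n|\Big)^k
\le\sum_{k\ge1}\big(8LA^2\|K\|\big)^k\,,
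\]
provided that $(2A)^{1/L}c_L\le A$. All series converge uniformly, which also gives holomorphy.
\end{proof}

\subsection{Adjusting the magnetization}

We now remove the non-contracting parts of $K^\sharp$. For $e\in\CC$, let $\Theta_e$ be the automorphism that multiplies terms of degree $n$ by $e^{-ne}$.

\begin{prop}\label{prop-step}
There exist $L$, $A$, and $\ve_1>0$ with the following property. On the set $|m-1|<1/20$, $\eta\in\cN$, $\|K\|<\ve_1$, there are bounded holomorphic functions $e,b,m',y'$ with values in $\CC$ and $K'$ with values in $\fB_A$ such that
\begin{equation}\label{step}
Z[m',K']-1=(1+b)\,\Theta_e\big(\cE Z[m,K]-1\big)\,.
\end{equation}
Write $K=yP_m+R$ and $R':=K'-y'P'_{m'}$, and put $\ve:=|y|+\|R\|$. Then, uniformly in $\hat\nu$,
\begin{align*}
y'&=\lambda\,y+\bigO(\|R\|+\ve^2)\,,&\lambda&:=L\,e^{-m^2u(\eta)}\,,
\\
R'&=\cL R+\bigO(\ve^2)\,,&\|\cL\|&\le1/4\,,
\end{align*}
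for a linear operator $\cL$, and $|e|+|b|+|m'-m|=\bigO(\|R\|+\ve^2)$. Under parity, $e,b,m'$ are even, $y'$ is odd, and $K\mapsto K'$ is equivariant. Real data give real values.
\end{prop}

\begin{proof}
\emph{Step 1.} We define
\begin{align*}
b&:=K_2^\sharp(0)_{++}\,,& e&:=b+K_1^\sharp(0)_{++}\,,
\\
y'&:=K_1^\sharp(0)_{+-}\,,& m'-m&:=\partial_zK_1^\sharp(z)_{++}\big|_{z=0}-mK_1^\sharp(0)_{++}\,,
\end{align*}
where $z$ stands for a constant function. Put $F:=\Theta_e(I_m+K^\sharp)$, which belongs to $\fB_A$ when $|e|$ is small. The right side of \eqref{step}, plus $1$, equals $(1+bF)(1-F)^{-1}$. Hence \eqref{step} holds with
\[
K':=(1+b)F(1+bF)^{-1}-I_{m'}\,.
\]
Holomorphy, boundedness, and the symmetries are clear. To first order in $K$ we have $R'=QK^\sharp$, where
\[
QK^\sharp:=K^\sharp-(e-b)I_m-bI_m^2-(m'-m)\,\partial_mI_m-y'P_m'\,.
\]
The linear operator $Q$ annihilates $I_m$, $I_m^2$, $\partial_mI_m$, and $P_m'$. Its norm on $\fB_A$ is bounded independently of $L$ and $A$.

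Let $\mathcal T$ be the derivative of $K\mapsto K^\sharp$ at zero. It is the sum of the terms \eqref{girsanov} with one polymer whose closure is $[0,nL]$. For $K=P_m$, the whole dependence on $\zeta$ in \eqref{dressed} is $e^{m\int\bar\tau\zeta}$, with $\bar\tau$ jumping at the position of the flip. So each flip is multiplied by $e^{-m^2u(\eta)}$, and summing over $L$ blocks gives $\mathcal TP_m=\lambda P'_m$. In view of Cauchy's estimates it only remains to show that $\cL:=Q\mathcal T$ has norm at most $1/4$.

\smallskip\noindent\emph{Step 2.} Polymers of length $n\ge3$ contribute at most
\[
L\sum_{n\ge3}c_L^nA^{n/L+2}|K_n|\le L\,\|K\|\sup_{n\ge3}\big(c_LA^{-1/4}\big)^n
\]
to $\|\mathcal TK\|$. For fixed $L$, this is an arbitrarily small multiple of $\|K\|$ when $A$ is large.

\smallskip\noindent\emph{Step 3.} A polymer $[q,q+n]$ with $n\le2$ contributes $e^{m\int\bar\tau\phi}\,k_{\tau\tau'}(f_q)$, where $f_q:=\phi(q+\cdot)$ and the entire function $k_{\tau\tau'}$ does not depend on $q$. By \eqref{fernique} and $\operatorname{Re}m^2\ge0.9$,
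\[
|k_{\tau\tau}(f)|\le c\,|K_n|\,e^{4|f|_n}\,,\qquad
|k_{\tau,-\tau}(f)|\le c\,L^{-3/4}|K_n|\,e^{4|f|_n}\,.
\]
Moreover, $k_{-\tau,-\tau'}(f)=k_{\tau\tau'}(-f)$. With $|\psi|$ denoting the norm on the closure,
\[
|f_q|_n\le2L^{-1}|\psi|\,,\qquad|f_q-f_q(0)|_n\le c\,L^{-4/3}|\psi|\,.
\]
We expand $k_{\tau\tau'}$ by Taylor's formula and bound the remainders by Cauchy's estimates. The error terms below are understood as multiples of $|K_n|e^{2|\psi|}$. This is possible since $|m|+10/L<3/2$, so that powers of $|\psi|$ can be absorbed.

If $\tau=\tau'$, the contribution of the polymer is
\[
e^{\tau m\int\psi}\big(k_{++}(0)+\tau\,k'\,L^{-1}\psi(q/L)\big)+\bigO(L^{-4/3})\,,
\]
where $k'$ is the derivative of $k_{++}$ at zero along the constant function $1$. There are $L$ or $L-1$ positions $q$ inside one coarse block, and the Riemann sum of $\psi$ differs from $\int_0^1\psi$ by at most $cL^{-1/3}|\psi|$. So these positions add up to a linear combination of $I_m$ and $\partial_mI_m$, plus $\bigO(L^{-1/3})$. For $n=2$ there is one more position, which straddles two coarse blocks. It gives $k_{++}(0)I_m^2+\bigO(L^{-1})$.

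If $\tau\ne\tau'$, we replace $k_{\tau\tau'}(f_q)$ by $k_{+-}(0)$, at a cost $\bigO(L^{-7/4})$ per position. The factor $e^{m\int\bar\tau\phi}$ changes by a relative amount of order $|\psi|/L$ when the jump is moved within its block. Hence the positions inside one coarse block add up to $L\,k_{+-}(0)P'_m+\bigO(L^{-3/4})$. The straddling position is $\bigO(L^{-3/4})$.

In all cases the closure has at most $n$ coarse blocks, so no power of $A$ is lost. The main terms are annihilated by $Q$. Thus the short polymers contribute at most $cL^{-1/3}$ to $\|\cL\|$. We choose first $L$ and then $A$ large.
\end{proof}

\section{The flow of the running parameters}\label{sec-flow}

We now iterate Proposition~\ref{prop-step}, relate the result to the pressure, and derive \eqref{KT}. Except in Lemma~\ref{le-pressure} and its uses, $\alpha$ may be complex.

Let $h:=\log L$ and $\ell_j:=\ell_0L^j$, with an integer $\ell_0$. Let $w^{<\ell}$ be the part of the integral \eqref{polya} with $r<\ell$. In the $j$-th step we use
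\[
\eta_j:=\alpha\varrho_j\,,\qquad\varrho_j(dr):=\ell_j^4\varrho(\ell_jr)\,dr\quad\text{on }[1,L]\,.
\]
In the original units this is the covariance $C_j:=\alpha(w^{<\ell_{j+1}}-w^{<\ell_j})$. The measure $\hat\nu$ is the normalized image of $\nu|_{[0,\ell_j]}$ on $[0,1]$. We denote the corresponding element $P_{m_j}$ by $P_j$.

By \eqref{polya}, $\|\varrho_j-\eta_*\|=\bigO(\ell_j^{-\vartheta})$. We fix $\ell_0$ so large that this distance is below $L^{-3}/400$ for all $j$. The symbol $\theta$ denotes a fixed number in $(0,1)$ with $\theta\ge\max\{L^{-\vartheta},1/2\}$.

\subsection{The initial step and a priori bounds}

Let $U_0$ be defined like $U$, with $w^{<\ell_0}$ in place of $C$. For a path $S$ on $[0,n\ell_0]$, let $\hat S$ be its extension to $\RR$ by constants. We start from
\[
Z^{(0)}_n(\phi)_{\tau\tau'}:=\int_{S(0)=\tau,\;S(n\ell_0)=\tau'}
\exp\Big(-\alpha U_0(\hat S)+\int_0^nS(\ell_0t)\phi(t)\,dt\Big)\,\Pi(dS)\,.
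\]
The function $U_0\ge0$ is additive over groups of jumps at distance at least $\ell_0$. So \eqref{words} applies with $m=1$, where now $K^\flat_n$ is the contribution of the paths that jump in every block. For $|\alpha-1|<1/2$ and complex $\Delta$, we have $|K_n^\flat|\le c\,(e^{|\Delta|\ell_0}-1)^n$. Consequently, for small $\Delta$,
\[
Z^{(0)}=Z[m_0,y_0P_0+R_0]\,,\qquad m_0:=1\,,\qquad y_0:=\Delta\,\ell_0\,e^{-\alpha u_0}\,,
\]
where $u_0$ is the value of $U_0$ on a single jump. Paths with an even number of jumps contribute to the diagonal, the others to the off-diagonal. Hence $\|R_0^\ev\|\le c|y_0|^2$ and $\|R_0^\od\|\le c|y_0|^3$.

Proposition~\ref{prop-step} now defines $m_j,y_j,R_j,e_j,\lambda_j$, and $Z^{(j)}:=Z[m_j,y_jP_j+R_j]$, as long as the data stay in its domain. They are holomorphic in $\alpha$. We put
\[
x_j:=\alpha m_j^2-1\,,\qquad s_j:=|x_j|+|y_j|\,,
\]
and call $j$ \emph{admissible} if $|\alpha-1|\le\delta_1$ and $s_i\le\delta_1$ for all $i\le j$.

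\begin{lem}\label{le-apriori}
If $\delta_1>0$ is small enough and $j$ is admissible, then the next step is defined, $|\lambda_j-1|\le1/20$, and
\begin{gather*}
\|R_j^\ev\|\le c|y_j|^2\,,\qquad\|R_j^\od\|\le c|y_j|^3\,,
\\
y_{j+1}=\lambda_jy_j\big(1+\bigO(|y_j|^2)\big)\,,\qquad|e_j|+|m_{j+1}-m_j|\le c|y_j|^2\,.
\end{gather*}
The same is true if one of the $\eta_i$ is changed by at most $L^{-3}/400$ in total variation.
\end{lem}

\begin{proof}
The bound on $\lambda_j$ follows from $m_j^2u(\eta_j)=(1+x_j)\,u(\varrho_j)$, and a change of $\eta_j$ of the stated size moves $u(\eta_j)$ by less than $10^{-3}$. Suppose that $\|R_j^\ev\|\le B_1|y_j|^2$ and $\|R_j^\od\|\le B_2|y_j|^3$. Let $\delta_1$ be small depending on $B_1,B_2$. By parity, Taylor expansion gives
\begin{align*}
\|R_{j+1}^\ev\|&\le(B_1/4+c)|y_j|^2\,,
\\
\|R_{j+1}^\od\|&\le(B_2/4+c+cB_1)|y_j|^3\,,
\\
|y_{j+1}-\lambda_jy_j|&\le c\,(1+B_1+B_2)|y_j|^3\,,
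\end{align*}
with $c$ independent of $B_1,B_2$. In particular, $|y_{j+1}|\ge0.9\,|y_j|$. The induction closes if we choose $B_1$ large, then $B_2$ large, and then $\delta_1$ small. The last bound holds since $e$ and $m'$ are even.
\end{proof}

\subsection{Comparison with the pressure}

Let $\alpha$ be real and define
\begin{equation}\label{pj}
p_0:=\frac\alpha2\int w^{<\ell_0}\,,\qquad
p_{j+1}:=p_j+\frac{m_j^2}2\int C_j+\frac{e_j}{\ell_{j+1}}\,.
\end{equation}

\begin{lem}\label{le-pressure}
If $j$ is admissible, then $|p(\alpha w)-p_j|\le c/\ell_j$. This remains true, for the correspondingly modified interaction, after a real change of one $\eta_i$, $i<j$, as in Lemma~\ref{le-apriori}.
\end{lem}

\begin{proof}
We claim that, for $n\ge1$ and $T=n\ell_j$, the entry $Z_n^{(j)}(\phi)_{\tau\tau'}$ equals a positive constant, independent of $n$, times
\begin{equation}\label{paths}
e^{-p_jT}\int\exp\Big(\frac\alpha2\int_0^T\!\!\int_0^Tw^{<\ell_j}(t-t')S(t)S(t')\,dt\,dt'
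+\int_0^nS(\ell_jt)\phi(t)\,dt+\mathfrak b(S)\Big)\,\Pi(dS)\,.
\end{equation}
The integral runs over paths from $\tau$ to $\tau'$, and the boundary term $\mathfrak b$ is real and bounded uniformly in $n$ and $S$. For $j=0$ this is the definition. In the induction step we perform the Gaussian integral \eqref{dressed} for fixed $S$. It adds $C_j$ to the interaction and subtracts $\frac12m_j^2T\int C_j$ from the exponent. The remaining terms involve the two dressing factors, and they are bounded since $C_j$ has finite range. Then \eqref{step} accounts for $e_j$.

Hence the exponential growth rate in $n$ of $Z_n^{(j)}(0)_{++}+Z_n^{(j)}(0)_{+-}$ is $\ell_j\,(p(\alpha w^{<\ell_j})-p_j)$. At $\phi=0$ all matrices commute with $\sigma_1$. So these numbers are the Taylor coefficients of $1/f(z)$, where
\[
f(z):=1-z-\sum_{n\ge1}\big(K_n(0)_{++}+K_n(0)_{+-}\big)z^n\,,\qquad K:=y_jP_j+R_j\,.
\]
By Rouch\'e's theorem, $f$ has exactly one zero in $|z|<2$, and it is close to $1$. The growth rate is therefore bounded. Finally, $\|w-w^{<\ell_j}\|_1\le c/\ell_j$.
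\end{proof}

\subsection{The scaling equations}

\begin{prop}\label{prop-KT}
After decreasing $\delta_1$, there are numbers $v_j$, holomorphic in $\alpha$ and positive for real $\alpha$, such that $|v_j|\asymp|y_j|^2$ and, for admissible $j$,
\begin{align}\label{flow-x}
x_{j+1}-x_j&=-h\,v_j\big(1+\bigO(s_j+\theta^j)\big)\,,
\\\label{flow-v}
\log(v_{j+1}/v_j)&=-2h\,x_j+\bigO\big(|v_j|+\theta^j|x_j|\big)\,.
\end{align}
Initially, $x_0=\alpha-1$ and $v_0=4\kappa^2\Delta^2(1+\bigO(|\alpha-1|))$. Moreover, $D_j:=x_j^2-v_j$ satisfies
\begin{equation}\label{flow-D}
|D_{j+1}-D_j|\le c\,|v_j|\,s_j\,(s_j+\theta^j)\,.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Put $r_j:=R_j^\ev/y_j^2$. By Lemma~\ref{le-apriori}, parity, and Taylor's formula,
\begin{align*}
r_{j+1}&=\lambda_j^{-2}(\cL_jr_j+q_j)+\bigO(|y_j|^2)\,,
\\
x_{j+1}-x_j&=y_j^2\,\big(a_j(r_j)+a_j'\big)+\bigO(|y_j|^4)\,.
\end{align*}
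Here $\cL_j$ and the linear functional $a_j$ are first derivatives, at $K=0$, of the map of Proposition~\ref{prop-step} on even elements. The quantities $q_j$ and $a_j'$ are given by second derivatives in the direction $P_j$.

These coefficients are Lipschitz functions of $(m_j,\eta_j,P_j)$. Thus they differ by $\bigO(|x_j|+\theta^j)$ from their values $\cL,q,a,a'$ at $m=\alpha^{-1/2}$, $\eta=\alpha\eta_*$, and Lebesgue measure $\hat\nu$. At those values $\lambda=1$. Let $r_*:=(1-\cL)^{-1}q$. Then
\[
\|r_{j+1}-r_*\|\le\tfrac13\|r_j-r_*\|+c\,(s_j+\theta^j)\,.
\]
Since $s_{j+1}\ge0.8\,s_j$ and $\theta\ge1/2$, we get $\|r_j-r_*\|\le c(s_j+\theta^j)$. Consequently,
\begin{equation}\label{beta}
x_{j+1}-x_j=-h\,y_j^2\,\big(\beta(\alpha)+\bigO(s_j+\theta^j)\big)\,,
\end{equation}
where $\beta(\alpha):=-(a(r_*)+a')/h$ is holomorphic and real on the real axis. We define
\[
v_j:=\beta(\alpha)\,y_j^2\prod_{i\ge j}\big(L\,e^{-u(\varrho_i)}\big)^2\,.
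\]
The product is $1+\bigO(\theta^j)$. If $\beta(1)>0$, then \eqref{flow-x} follows from \eqref{beta}. Lemma~\ref{le-apriori} gives $v_{j+1}/v_j=e^{-2x_ju(\varrho_j)}(1+\bigO(|y_j|^2))$, which is \eqref{flow-v}. These two equations imply \eqref{flow-D}, because the terms $2hx_jv_j$ cancel. It remains to show that $v_0=4\kappa^2\Delta^2$ at $\alpha=1$.

\smallskip\noindent\emph{Step 2.} Let $\alpha=1$, fix $j$, and let $\Delta\to0$. Then $|y_i|\le c\Delta$ and $m_i=1+\bigO(\Delta^2)$ for $i\le j$. We compute
\[
\partial_z\log Z_1^{(j)}(z)_{++}\big|_{z=0}
\]
in two ways. Since $P_j$ is off-diagonal, it equals $m_j+\bigO(\|R_j^\ev\|)$. By \eqref{paths} it is also the mean of the average of $S$ over $[0,\ell_j]$, with $S=+$ at both ends.

To leading order the dressing factors just extend the path by $+1$. So a pair of jumps at distance $r$ has the relative weight $\Delta^2e^{-V_j(r)}$, where $V_j(r):=4\int_0^\infty\min\{t,r\}w^{<\ell_j}(t)\,dt$. By \eqref{kappa},
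\[
e^{-V_j(r)}=\kappa^2r^{-2}\big(1+\bigO(r^{-\vartheta}+r/\ell_j)\big)\,,\qquad1\le r\le\ell_j\,.
\]
The coefficient of $\Delta^2$ in the mean is therefore
\[
-\frac2{\ell_j}\iint_{0<t<t'<\ell_j}(t'-t)\,e^{-V_j(t'-t)}\,\nu(dt)\,\nu(dt')=-2\kappa^2hj+\bigO(1)\,.
\]
Hence $\lim_{\Delta\to0}x_j/\Delta^2=-4\kappa^2hj+\bigO(1)$, uniformly in $j$. By \eqref{beta} the same limit equals $-hj\,v_0/\Delta^2+\bigO(1)$, where $v_0/\Delta^2$ does not depend on $\Delta$. Letting $j\to\infty$ we find $v_0=4\kappa^2\Delta^2$, and in particular $\beta(1)>0$.
\end{proof}

\section{A Hellmann-Feynman formula for the two-point function}\label{sec-HF}

Next, we show that $m_j^2$ is the value of the two-point function on the scale $\ell_j$. The error is smaller by a factor $s_j$ than the effects we wish to detect.

\begin{prop}\label{prop-HF}
Let $\alpha$ be real and let $j$ be admissible with $s_j\le\delta_1/4$. Then every stationary Gibbs measure $\mu$ satisfies
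\begin{equation}\label{HF1}
\alpha\,\overline G_\mu(r)=1+x_j+\bigO(v_j)\,,\qquad\ell_j\le r\le\ell_{j+1}\,.
\end{equation}
If $j\ge1$ and $s_j\le\delta_1/8$, then also
\begin{equation}\label{HF2}
\alpha\,G(t)=1+x_j+\bigO(v_j)\,,\qquad\ell_j\le t\le\ell_{j+1}\,.
\end{equation}
\end{prop}

\begin{proof}
Add to $\eta_j$ an atom of mass $\ve\in\{0,\pm L^{-3}/400\}$ at $r/\ell_j$. This adds the function $V_\ve(t):=\ve\,\ell_j^{-3}(r-|t|)_+$ to the interaction and leaves the steps before $j$ unchanged.

Let $k>j$ be the largest integer with $2^{k-j}|y_j|\le\delta_1/2$. By Lemma~\ref{le-apriori} the modified flow is admissible up to $k$, with
\[
|y_i|\le2^{i-j}|y_j|\,,\qquad|e_i|+|m_i-m_j|\le c\,4^{i-j}y_j^2\,,\qquad j\le i\le k\,.
\]
Since $L\ge32$, we have $1/\ell_k\le c\,y_j^2/\ell_j$. Lemma~\ref{le-pressure} and \eqref{pj} thus give
\[
p(\alpha w+V_\ve)=p_j+\frac{m_j^2}2\Big(\alpha\int(w-w^{<\ell_j})+\ve\,r^2\ell_j^{-3}\Big)+\bigO(y_j^2/\ell_j)\,.
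\]
Subtracting the case $\ve=0$ and applying (F3) we obtain
\[
\ve\,r^2\ell_j^{-3}\,\big(\overline G_\mu(r)-m_j^2\big)\le c\,y_j^2/\ell_j\,.
\]
This holds for both signs of $\ve$, and \eqref{HF1} follows.

Now let $\mu$ be the measure in (F1). We have
\[
\frac92\,\overline G_\mu(3r)-4\,\overline G_\mu(2r)+\frac12\,\overline G_\mu(r)
=\frac1{r^2}\int_r^{3r}\big(r-|t-2r|\big)\,G(t)\,dt\,.
\]
The right side is an average of $G$, so it lies between $G(3r)$ and $G(r)$. We choose $r=t$ and $r=t/3$, and use \eqref{HF1} on the scales $j-1,j,j+1$. This proves \eqref{HF2}.
\end{proof}

\section{The critical coupling}\label{sec-crit}

Solutions of \eqref{KT} conserve $x^2-v$, and the critical solution is $x=1/l$. In this section we tune $\alpha$ so that $D_j\to0$. We also show that $D_j$ responds linearly to a change of $\alpha$, for which we use holomorphy.

\begin{prop}\label{prop-crit}
There exist $\Delta_0,\delta_2>0$ such that, for every $\Delta\in(0,\Delta_0]$, we find $\alpha_c=1+2\kappa\Delta+\bigO(\Delta^2)$ and $\gamma>0$ with the following properties. The error terms in (1) and (2) may depend on $\Delta$, but the constant $c$ does not.

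\smallskip\noindent(1) At $\alpha=\alpha_c$ all $j$ are admissible, $v_j\le c\,x_j^2$, and $1/x_j=hj+\bigO(\log j)$, as $j\to\infty$.

\smallskip\noindent(2) For real $\alpha\ne\alpha_c$ near $\alpha_c$, there is $d=(1+o(1))\,\gamma\,(\alpha-\alpha_c)$ such that, as long as $x_j\ge-\delta_2$, the index $j$ is admissible, $s_j\le\delta_1/8$, and
\begin{equation}\label{Dd}
|D_j-d|\le c\,\big(|x_j|+\sqrt{|d|}\big)^3\,.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Put $n_j:=(2\kappa\Delta)^{-1}+hj$ and fix a small number $\ve_2>0$. Suppose that, for some $j$ and some complex $\alpha$, the index $j$ is admissible and
\begin{equation}\label{epoch}
|1/x_j-n_j|\le n_j/10\,,\qquad|D_j|\le\ve_2\,n_j^{-2}\,.
\end{equation}
Let $j'$ be the first index with $n_{j'}\ge2n_j$. For $j\le i<j'$, and as long as $|1/x_i-n_i|\le n_i/2$ and $|D_i|\le2\ve_2n_j^{-2}$, we have $v_i=x_i^2(1+\bigO(\ve_2))$ and $s_i\le c/n_j$. Then \eqref{flow-x} and \eqref{flow-D} give
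\begin{align*}
1/x_{i+1}-1/x_i&=h\big(1+\bigO(\ve_2+n_j^{-1}+\theta^i)\big)\,,
\\
|D_{i+1}-D_i|&\le c\,n_j^{-3}(n_j^{-1}+\theta^i)\,.
\end{align*}
If $\ve_2$ is small and $\Delta$ is small depending on $\ve_2$, then these conditions persist up to $j'$, and
\begin{equation}\label{epoch2}
|1/x_{j'}-n_{j'}|\le n_{j'}/10\,,\qquad|D_i-D_j|\le c\,n_j^{-3}\,,\quad j\le i\le j'\,.
\end{equation}

\smallskip\noindent\emph{Step 2.} Define $j_0:=0$, $j_{k+1}:=j_k'$, and $N_k:=n_{j_k}$. Let $\mathbb D_k$ be the disc of radius $\ve_2N_k^{-2}$ about zero. We construct decreasing domains $\Omega_k$, symmetric about the real axis, on which \eqref{epoch} holds for $j=j_k$ and which $\alpha\mapsto D_{j_k}$ maps conformally onto $\mathbb D_k$.

In the variable $z=N_0(\alpha-1)$ we have $N_0^2D_0=z^2-1+\bigO(\Delta)$ near $z=1$. This defines $\Omega_0$, and $\partial_\alpha D_0\asymp\Delta$ is positive on its real points.

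Given $\Omega_k$, we regard $D_{j_{k+1}}$ as a function of $D=D_{j_k}\in\mathbb D_k$. By \eqref{epoch2} it has the form $D+f_k(D)$ with $|f_k|\le cN_k^{-3}$. On the disc of half the radius, Cauchy's estimate gives $|f_k'|\le c/(\ve_2N_k)<1/2$. So the map is injective there. By Rouch\'e's theorem its image contains $\mathbb D_{k+1}$, whose radius is at most a quarter of that of $\mathbb D_k$. We let $\Omega_{k+1}$ be the preimage of $\mathbb D_{k+1}$.

On $\Omega_k$ we have
\[
\partial_\alpha D_{j_k}=\partial_\alpha D_0\prod_{i<k}\big(1+f_i'(D_{j_i})\big)\,,\qquad\sum_iN_i^{-1}\le c\Delta\,.
\]
Hence the $\Omega_k$ shrink to a single real point $\alpha_c$. Moreover, $\sup_{\Omega_k}|\partial_\alpha D_{j_k}-\gamma|\to0$ for some $\gamma>0$.

At $\alpha_c$ we have $D_j\to0$, so that \eqref{epoch2} implies $|D_j|\le c\,n_j^{-3}$ for all $j$. The case $j=0$ yields $\alpha_c=1+2\kappa\Delta+\bigO(\Delta^2)$. Furthermore, $v_j=x_j^2(1+\bigO(1/n_j))$. Therefore $1/x_{j+1}-1/x_j=h+\bigO(1/n_j+\theta^j)$, which proves (1).

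\smallskip\noindent\emph{Step 3.} Let $\alpha\in\Omega_k\setminus\Omega_{k+1}$ be real, with $k$ large, and put $d:=D_{j_k}(\alpha)$. Then $|d|\asymp N_k^{-2}\asymp x_{j_k}^2$. Since $D_{j_k}(\alpha_c)=\bigO(N_k^{-3})$, Step~2 gives $d=(1+o(1))\gamma(\alpha-\alpha_c)$. For $j\le j_k$, the bound \eqref{Dd} follows from \eqref{epoch2}.

For $i\ge j_k$ we have $\theta^{2i}\le|d|$ and $s_i^2\le c(x_i^2+|D_i|)$. As long as $s_i$ is small, \eqref{flow-x} shows that $x_i-x_{i+1}\ge hv_i/2>0$, and \eqref{flow-D} becomes
\[
|D_{i+1}-D_i|\le c\,(x_i-x_{i+1})\big(x_i^2+|d|+|D_i-d|\big)\,.
\]
We sum this from $j_k$ to $j-1$. If $x_j\ge-\delta_2$ and $\delta_2$ is small, then the terms containing $|D_i-d|$ can be absorbed, and we obtain \eqref{Dd}. In turn, \eqref{Dd} gives $v_j\le c(x_j^2+|d|)$. This keeps $s_j$ small and closes the induction.
\end{proof}

\section{The two phases}\label{sec-phases}

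We now combine Propositions~\ref{prop-HF} and~\ref{prop-crit}. Throughout this section $\Delta\in(0,\Delta_0]$ is fixed and $\alpha$ is real and close to $\alpha_c$.

\subsection{The critical point}

Let $\alpha=\alpha_c$ and $\ell_j\le t\le\ell_{j+1}$, so that $hj=\log t+\bigO(1)$. By \eqref{HF2} and Proposition~\ref{prop-crit}(1),
\[
\alpha_cG(t)-1=x_j+\bigO(x_j^2)=\frac1{\log t}+\bigO\Big(\frac{\log\log t}{\log^2t}\Big)\,.
\]
This is Theorem~\ref{thm2}(1). In particular, $\alpha_cM(\alpha_c)^2=1$.

\subsection{The ordered phase}

Let $\alpha>\alpha_c$, so that $d>0$. If $|x_j|\le\sqrt d/2$, then \eqref{Dd} would give $v_j=x_j^2-D_j<0$, which is impossible. A single step changes $x_j$ by at most $c(x_j^2+d)$, so it cannot jump over this interval. Hence $x_j>\sqrt d/2$ for all $j$, and all $j$ are admissible.

By \eqref{flow-x} and \eqref{flow-v}, the sequence $x_j$ is eventually decreasing and has a limit $x_\infty>0$, while $v_j\to0$ exponentially. Then \eqref{HF2} and \eqref{Dd} yield
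\[
\alpha M^2-1=x_\infty=\sqrt d\,\big(1+\bigO(\sqrt d)\big)\,.
\]
This proves Theorem~\ref{thm1}(2).

Since $x_j-x_\infty$ and $v_j$ are summable, \eqref{flow-v} implies $v_j\asymp\ell_j^{-2x_\infty}$, with constants depending on $\alpha$. For large $j$, summation of \eqref{flow-x} gives
\[
x_j-x_\infty\asymp\sum_{i\ge j}v_i\asymp v_j/x_\infty\,,
\]
now with constants independent of $\alpha$. If $x_\infty$ is small, this dominates the error $\bigO(v_j)$ in \eqref{HF2}. Thus $G(t)-M^2\asymp v_j$ for $\ell_j\le t\le\ell_{j+1}$, which is Theorem~\ref{thm2}(2).

For $\alpha\ge\alpha_c$, \eqref{HF1} and \eqref{ergodic} show that $\mu[\overline S^{\,2}]=M^2$ for every stationary Gibbs measure $\mu$. By (F2) it follows that $|\overline S|=M$ almost surely.

\subsection{The disordered phase}

Let $\alpha<\alpha_c$, so that $d<0$. By \eqref{Dd}, as long as $x_j\ge-\delta_2$,
\[
v_j=(x_j^2+|d|)\big(1+\bigO(|x_j|+\sqrt{|d|})\big)\,.
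\]
Put $\Phi(x):=|d|^{-1/2}\arctan(x/\sqrt{|d|})$. Then \eqref{flow-x} reads
\[
\Phi(x_j)-\Phi(x_{j+1})=h+\bigO\big(|x_j|+\sqrt{|d|}+\theta^j\big)\,.
\]
In particular, $x_j$ becomes negative and passes every level $-\delta'$ with $0<\delta'\le\delta_2/2$. Up to that time the sum of the error terms is bounded by a constant, depending on $\Delta$, plus
\[
c\int_{-1}^1\frac{|x|+\sqrt{|d|}}{x^2+|d|}\,dx=\bigO\big(\log(1/|d|)\big)\,.
\]
Since $x_0=\alpha-1$ stays away from zero as $d\to0$, the first index $j(\delta')$ with $x_j\le-\delta'$ satisfies
\begin{equation}\label{exit}
h\,j(\delta')=\frac\pi{\sqrt{|d|}}+\bigO\big(\log(1/|d|)\big)\,.
\end{equation}
At this index $x_j=-\delta'+\bigO(\delta'^2)$ and $v_j=\bigO(\delta'^2)$, provided that $|d|\le\delta'^2$.

Let $\delta\le\delta_0$, with $\delta_0$ sufficiently small. By \eqref{HF2}, we have $\alpha G(\ell_j)>1-\delta$ at $j=j(\delta/2)$ and $\alpha G(\ell_j)<1-\delta$ at $j=j(2\delta)$. Since $G$ is non-increasing, $\xi_\delta$ lies between these two scales. So \eqref{exit} proves Theorem~\ref{thm1}(3).

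Finally, \eqref{HF1} at $j=j(2\delta_0)$ shows that $\alpha\overline G_\mu(\ell_j)<1$ for every stationary Gibbs measure. Lemma~\ref{le-Thouless} then gives $M(\alpha)=0$ for all $\alpha<\alpha_c$ close to $\alpha_c$. By the monotonicity in (F1), this extends to all $\alpha<\alpha_c$. This completes the proof of Theorem~\ref{thm1}(1).
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{ACCN} M.~Aizenman, J.~T.~Chayes, L.~Chayes, and C.~M.~Newman. Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models. \emph{J. Stat. Phys.} \textbf{50} (1988), 1--40.

\bibitem{AY} P.~W.~Anderson and G.~Yuval. Some numerical results on the Kondo problem and the inverse square one-dimensional Ising model. \emph{J. Phys. C} \textbf{4} (1971), 607--620.

\bibitem{AYH} P.~W.~Anderson, G.~Yuval, and D.~R.~Hamann. Exact results in the Kondo problem. II. \emph{Phys. Rev. B} \textbf{1} (1970), 4464--4473.

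\bibitem{BHKP} V.~Betz, B.~Hinrichs, M.~N.~Kraft, and S.~Polzer. On the Ising phase transition in the infrared-divergent spin boson model. Preprint (2025).

\bibitem{BCRS} J.~Bhattacharjee, S.~Chakravarty, J.~L.~Richardson, and D.~J.~Scalapino. Some properties of a one-dimensional Ising chain with an inverse-square interaction. \emph{Phys. Rev. B} \textbf{24} (1981), 3862--3865.

\bibitem{BrayMoore} A.~J.~Bray and M.~A.~Moore. Influence of dissipation on quantum coherence. \emph{Phys. Rev. Lett.} \textbf{49} (1982), 1545--1549.

\bibitem{Brydges} D.~C.~Brydges. Lectures on the renormalisation group. In: \emph{Statistical Mechanics}, IAS/Park City Math. Ser. \textbf{16}, Amer. Math. Soc., 2009, 7--93.

\bibitem{Chakravarty} S.~Chakravarty. Quantum fluctuations in the tunneling between superconductors. \emph{Phys. Rev. Lett.} \textbf{49} (1982), 681--684.

\bibitem{DGT} H.~Duminil-Copin, C.~Garban, and V.~Tassion. Long-range models in 1D revisited. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{60} (2024), 232--241.

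\bibitem{Falco} P.~Falco. Kosterlitz-Thouless transition line for the two dimensional Coulomb gas. \emph{Comm. Math. Phys.} \textbf{312} (2012), 559--609.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy. \emph{Comm. Math. Phys.} \textbf{84} (1982), 87--101.

\bibitem{Georgii} H.-O.~Georgii. \emph{Gibbs Measures and Phase Transitions.} Second edition, de Gruyter, 2011.

\bibitem{IN} J.~Z.~Imbrie and C.~M.~Newman. An intermediate phase with slow decay of correlations in one dimensional $1/|x-y|^2$ percolation, Ising and Potts models. \emph{Comm. Math. Phys.} \textbf{118} (1988), 303--336.

\bibitem{KM} M.~K\"onenberg and O.~Matte. The mass shell in the semi-relativistic Pauli-Fierz model. \emph{Ann. Henri Poincar\'e} \textbf{15} (2014), 863--915.

\bibitem{Kosterlitz} J.~M.~Kosterlitz. Phase transitions in long-range ferromagnetic chains. \emph{Phys. Rev. Lett.} \textbf{37} (1976), 1577--1580.

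\bibitem{Leggett} A.~J.~Leggett, S.~Chakravarty, A.~T.~Dorsey, M.~P.~A.~Fisher, A.~Garg, and W.~Zwerger. Dynamics of the dissipative two-state system. \emph{Rev. Mod. Phys.} \textbf{59} (1987), 1--85.

\bibitem{MMS} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} \textbf{17} (1977), 245--262.

\bibitem{Pizzo} A.~Pizzo. One-particle (improper) states in Nelson's massless model. \emph{Ann. Henri Poincar\'e} \textbf{4} (2003), 439--486.

\bibitem{SimonSokal} B.~Simon and A.~D.~Sokal. Rigorous entropy-energy arguments. \emph{J. Stat. Phys.} \textbf{25} (1981), 679--694.

\bibitem{Spohn} H.~Spohn. Ground state(s) of the spin-boson Hamiltonian. \emph{Comm. Math. Phys.} \textbf{123} (1989), 277--304.

\bibitem{SpohnDuemcke} H.~Spohn and R.~D\"umcke. Quantum tunneling with dissipation and the Ising model over $\RR$. \emph{J. Stat. Phys.} \textbf{41} (1985), 389--423.

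\bibitem{Thouless} D.~J.~Thouless. Long-range order in one-dimensional Ising systems. \emph{Phys. Rev.} \textbf{187} (1969), 732--733.

\end{thebibliography}

\end{document}
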